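# The double elliptic integrable system: commuting theta ratios, self-duality, and quantization for every polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1999 Braden, Marshakov, Mironov and Morozov proposed that certain ratios of theta functions of Seiberg–Witten curves Poisson commute, and that in the double elliptic case they define a self-dual integrable system. We prove both statements for any number of particles, and more generally for curves on an abelian surface with any polarization type. We relate this system to the classical Koroteev–Shakirov system by a canonical transformation. We also construct commuting quantum Hamiltonians for every polarization type $(M,N)$. The case $M=1$ of this last result is a recent theorem of Koroteev.

## 1. The problem and the results

Write $e(x)=\exp(2\pi i x)$. All phase spaces are complex.

### 1.1 The conjecture

Let $N\ge2$, $\operatorname{Im}\tau>0$ and $\operatorname{Im}\tau\operatorname{Im}\sigma>N(\operatorname{Im}\eta)^2$. The abelian surface
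$$A(\tau,\sigma,\eta)=\mathbb C^2/\langle(1,0),(0,1),(\tau,\eta),(N\eta,\sigma)\rangle$$
carries a polarization $L$ of type $(1,N)$. The smooth curves $C\in|L|$ have genus $N+1$. They are the double elliptic Seiberg–Witten curves [BH].

In the homology basis of [BH], the cycles $\alpha_i,\beta_i$ with $i\le N$ map to $(1,0),(\tau,\eta)$. The cycles $\alpha_{N+1},\beta_{N+1}$ map to $(0,1),(N\eta,\sigma)$. The period matrix therefore satisfies
$$\sum_{j\le N}T_{ij}=\tau,\qquad T_{i,N+1}=\eta\quad(i\le N),\qquad T_{N+1,N+1}=\sigma. \tag{1}$$

Let $a_1,\dots,a_N$ be the $\alpha$-periods of the Seiberg–Witten differential (§2.2). Their sum is constant on $|L|$. Take $z_1+\dots+z_N=0$ and the symplectic form $\sum da_i\wedge dz_i$. Put
$$\Theta_j=\sum_{\substack{n\in\mathbb Z^N\\ n_1+\dots+n_N=j}}e\Big(\tfrac12\sum_{i,k\le N}T_{ik}(a)n_in_k+n\cdot z\Big),\qquad H_j=\Theta_j/\Theta_0 .$$

The conjecture of [BMMM, MM1] is that $\{H_i,H_j\}=0$. The resulting system should also be self-dual under the exchange of coordinates and action variables.

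### 1.2 Previous results

- The two-body system and its duality were constructed in [BMMM]. Commutativity was tested in series expansions [MM1]. For the curves of the ordinary many-body systems, Marshakov [Ma] explained it using tau functions. The paper [ABMMZ] reduces it to theta-constant equations and proves the identities underlying the case $N=3$. The double elliptic case is recorded as unproved in [GZ2], and the self-dual $N$-body problem as open in [MM2].
- Koroteev and Shakirov [KS] proposed different, explicit quantum Hamiltonians. They left open the comparison with the theta ratios, and asked for a quantization of the curves of six-dimensional quiver theories. Grekov and Zotov [GZ1] wrote their generating function as a determinant.
- Zotov [Z] proved classical integrability of the Koroteev–Shakirov system with trigonometric or rational coordinates. Koroteev [K] proved its quantum commutativity in every rank, identified its formal eigenfunctions, and related its classical level sets to a generalized Kummer fibration. The results announced in [K] concern type $(1,N)$. They do not include the theta-ratio conjecture or double elliptic self-duality.
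- Birational maps between moduli spaces of sheaves induced by the Fourier–Mukai transform are well known. Gulbrandsen [G] and Yoshioka [Y] used them to construct the fibration of the Kummer variety that appears in §4.

### 1.3 New results

Let $A$ be an abelian surface and $L$ an ample line bundle with $d=h^0(L)\ge2$. We assume that $|L|$ contains a smooth curve. This holds for a general surface of each polarization type [BL, §10.1].

Section 2 defines a Seiberg–Witten phase space $\mathcal X(A)$ of dimension $2d-2$ and theta ratios on it. In type $(1,N)$ these are the objects of §1.1.

**Theorem 1 (the theta-ratio conjecture).** The theta ratios Poisson commute, and $d-1$ of them are functionally independent. In particular, $H_1,\dots,H_{N-1}$ form a Liouville integrable system for every $N$.

**Theorem 2 (self-duality).** Let $\hat A$ be the dual surface, with a suitably normalized holomorphic two-form. There is a birational canonical transformation $\mathcal X(A)\dashrightarrow\mathcal X(\hat A)$ that exchanges two Lagrangian fibrations:

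- level sets of the theta ratios of $A$ go to sets with a fixed Seiberg–Witten curve in $\hat A$;
- sets with a fixed curve in $A$ go to level sets of the theta ratios of $\hat A$.

Applying the transformation twice gives the map induced by $-1$ on $A$. For $A=A(\tau,\sigma,\eta)$ the dual surface is $A(\sigma,\tau,\eta)$.

Now fix $N\ge2$ and $M\ge1$, and put $d=MN$. For an integer $k$ with residue $k_0\in\{0,\dots,N-1\}$, set
$$\epsilon_N(k)=\frac{k(k-N)-k_0(k_0-N)}{2N}.$$
This is a nonnegative integer, and it vanishes exactly for $0\le k\le N$.

Call a tuple $(k_j,n_j)_{j=1}^d$ *admissible* if it lists each class of $\mathbb Z/N\times\mathbb Z/M$ once. It has a sign relative to a fixed ordering of the classes. For $c=(c_1,c_2)$ with $0\le c_1<M$ and $0\le c_2<N$, define
$$S_c=\sum\operatorname{sgn}(k,n)\prod_{j=1}^d p^{\epsilon_N(k_j)}w^{\epsilon_M(n_j)}t^{k_jn_j}\;x^{\bar k}y^{\bar n}. \tag{2}$$
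The sum is over admissible tuples with
$$\textstyle\sum k_j=\frac{d(N-1)}2+Nc_1,\qquad \sum n_j=\frac{d(M-1)}2+Mc_2 .$$
The bar subtracts the mean of the components, which removes the centre of mass.

Classically, $\log x_j$ and $\log y_j$ are conjugate variables, and we put $h_c=S_c/S_0$. In the quantum theory $y^nx^k=q^{n\cdot k}x^ky^n$, with a root $q^{1/d}$ fixed. For $M=1$, the determinant formula of [GZ1] identifies the $S_c$ with the Koroteev–Shakirov operators, up to constants and centre-of-mass factors.

**Theorem 3 (comparison).** Let $(A,L)$ be the surface attached to $(p,t,w)$ in §4. The particle system $(h_c)$ and the theta system on $\mathcal X(A)$ have the same family of spectral curves, up to a translation. Over a neighbourhood of any smooth spectral curve, their phase spaces are related by a bimeromorphic map that preserves the curve and is canonical up to a constant factor. For $M=1$ their Hamiltonians agree up to a constant projective transformation.

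**Theorem 4 (quantization).** For all $M\ge1$, $N\ge2$ and $q,t\in\mathbb C^*$, the operators $\mathsf H_c=S_0^{-1}S_c$ commute.

The inverse is taken in the ring of formal series defined in §5.1. Theorem 4 is new for $M\ge2$. When $\gcd(M,N)>1$, the polarization is not of type $(1,d)$ in any basis. We make no claim about Hilbert space realizations or quantum self-duality.

### 1.4 Method

Our method resembles the strategy of Pusztai [P], which goes back to [ABT]. To compute brackets on a reduced phase space, one extends the functions to the unreduced space. There a change of frame turns them into functions with known brackets.

Here the unreduced space is a moduli space of sheaves, and the reduction removes translations. The Fourier–Mukai transform is analogous to the gauge transformation in [P].

## 2. The phase space and its reduction

### 2.1 Standard facts

Fix a nonzero holomorphic two-form $\omega$ on $A$, and put $\ell=c_1(L)$ and $g=d+1$.

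**(a)** The moduli space of simple sheaves $F$ on $A$ is smooth, with tangent space $\operatorname{Ext}^1(F,F)$. The Yoneda product into $\operatorname{Ext}^2(F,F)\cong\mathbb C$ defines a closed nondegenerate two-form $\Omega$ [Mu2; HL, Ch. 10].

**(b)** Let $B$ be the irreducible $g$-dimensional family of all smooth curves of class $\ell$. Let $\mathcal J^\chi\to B$ parametrize line bundles of Euler characteristic $\chi$ on these curves. It is open in the moduli space of (a), and its fibres over $B$ are Lagrangian. Up to a universal constant, the induced pairing of $H^1(\mathcal O_C)$ with $T_CB=H^0(N_C)\cong H^0(K_C)$ is Serre duality [DM, §8].

**(c)** The Fourier–Mukai transform $\Phi:D^b(A)\to D^b(\hat A)$ is an equivalence, and $\hat\Phi\Phi=(-1)^*[-2]$. It sends the Chern character $(r,\ell,\chi)$ to $(\chi,-\hat\ell,r)$. Here $\hat\ell$ is the dual polarization, which has the same type as $\ell$ [Mu1; BL, Ch. 14].

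An equivalence preserves Yoneda products, and $\operatorname{Ext}^2(F,F)$ is one-dimensional. So whenever $\Phi$ takes an open family of simple sheaves to sheaves, up to shift, we have $\Phi^*\hat\Omega=\lambda\Omega$ for a nowhere vanishing function $\lambda$. Closedness gives $d\lambda\wedge\Omega=0$. In dimension at least four this implies
$$\Phi^*\hat\Omega=\lambda\Omega\quad\text{with }\lambda\in\mathbb C^*\text{ constant}. \tag{3}$$

**(d)** For $C\in B$, the Lefschetz theorem makes $H_1(C,\mathbb Z)\to H_1(A,\mathbb Z)$ surjective. Hence $\hat A$ embeds in $\operatorname{Jac}C$. Its lattice is the orthogonal complement of the kernel of this surjection. The complementary abelian subvariety is $P_C=\ker(\operatorname{Jac}C\to A)$, of dimension $d-1$.

### 2.2 Darboux coordinates

Work locally on $B$. Choose a primitive isotropic rank-two sublattice of the lattice of $\hat A$. Choose a symplectic basis $\alpha_i,\beta_i$ of $H_1(C,\mathbb Z)$ such that the span of the $\alpha_i$ contains this sublattice. Write $\operatorname{Jac}C=\mathbb C^g/(\mathbb Z^g+T\mathbb Z^g)$.

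We use two constant $2\times g$ matrices.

- The rows of $R$ are a basis of the chosen sublattice, written in terms of the $\alpha_i$.
- The rows of $E$ are the $\alpha$-periods of a basis of holomorphic one-forms on $A$.

Then $\operatorname{Lie}\hat A=R^{\mathsf T}\mathbb C^2$ and $\operatorname{Lie}P_C=\ker E$. By (d), $ER^{\mathsf T}$ is invertible. In the basis of §1.1, both matrices have rows $(1,\dots,1,0)$ and $(0,\dots,0,1)$.

The Seiberg–Witten periods are the local coordinates on $B$ defined by
$$da_i(v)=\oint_{\alpha_i}\iota_v\omega,\qquad v\in H^0(N_C).$$
Translating $C$ moves $a$ along $E^{\mathsf T}\mathbb C^2$ and does not change $T$.

Let $\kappa$ be the Riemann theta characteristic. Write points of $\mathcal J^0$ as $F=\kappa\otimes z$ with $z\in\operatorname{Jac}C$. Then $H^0(F)\neq0$ exactly when $\theta(z|T)=0$.

**Lemma 5.** After a constant normalization, $\Omega=\sum_{i=1}^g da_i\wedge dz_i$ on $\mathcal J^0$.

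*Proof.* By (b), the difference $\Omega-\sum da_i\wedge dz_i$ is annihilated by vertical vectors. It is closed, so it is the pullback of a form $\beta$ on $B$.

Consider the involution $F\mapsto\mathcal Ext^1(F,\mathcal O_A)=K_C\otimes F^{-1}$. It comes from an anti-equivalence, so it multiplies $\Omega$ by a scalar at each point. In coordinates it is $(a,z)\mapsto(a,-z)$, so the scalar is $-1$. It also fixes $\beta$. Hence $\beta=0$. ∎

### 2.3 Reduction

Let $\mathcal X^\chi$ denote a fibre of the map $F\mapsto(\det F,\det\Phi F)$ on $\mathcal J^\chi$.

**Lemma 6.**

1. $\mathcal X^\chi$ is an irreducible symplectic submanifold of dimension $2d-2$. It is a Lagrangian family of $P_C$-torsors over the smooth curves of one linear system.
2. $\mathcal X^0$ is locally given by $Ra=\text{const}$ and $Ez=\text{const}$.
3. If two functions of $(a,z)$ are invariant under $a\mapsto a+E^{\mathsf T}b$ for $b\in\mathbb C^2$, then their bracket restricts to the bracket of their restrictions to $\mathcal X^0$.

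*Proof.* Fixing $\det F=\mathcal O(C)$ fixes the linear system. Its tangent space is the kernel of $H^0(N_C)\to H^1(\mathcal O_A)$. By Serre duality this kernel is the annihilator of $\operatorname{Lie}\hat A$, which is given by $R\,da=0$.

Twisting $F$ by a point $s\in C$ multiplies $\det\Phi F$ by the line bundle on $\hat A$ corresponding to $s$. So, for fixed $C$, fixing $\det\Phi F$ selects a $P_C$-torsor. The spaces $\ker R$ and $\ker E$ are perfectly paired. This proves (1).

The twisting rule also gives $(\det\Phi\kappa)^2=\det\Phi\mathcal O_C\otimes\det\Phi K_C$. The right side is constant on $|L|$, because $[\mathcal O_C]=[\mathcal O]-[L^{-1}]$ and $[K_C]=[L]-[\mathcal O]$. So $\det\Phi\kappa$ is locally constant on the linear system, which proves (2).

Finally, write $a=a'+E^{\mathsf T}b$ and $z=z'+R^{\mathsf T}\xi$ with $Ra'=0$ and $Ez'=0$. Then
$$\Omega=da'\wedge dz'+d(E^{\mathsf T}b)\wedge d(R^{\mathsf T}\xi).$$
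The second summand contributes nothing to the bracket of functions independent of $b$. This proves (3). ∎

Let $\mathcal X(A)$ be the fibre $\mathcal X^0$ given locally by $C\in|L|$ and $Ez=0$. For $m\in\mathbb Z^2$ define, on the unreduced space,
$$\Theta_m(a,z)=\sum_{n\in\mathbb Z^g,\ Rn=m}e(\tfrac12 n\cdot Tn+n\cdot z).$$
The *theta ratios* are the restrictions of $\Theta_m/\Theta_0$ to $\mathcal X(A)$. In type $(1,N)$, the function $\Theta_{(j,0)}$ is the $\Theta_j$ of §1.1. In general,
$$\theta(z+R^{\mathsf T}\xi\,|\,T)=\sum_m\Theta_m(a,z)\,e(m\cdot\xi). \tag{4}$$

## 3. Proofs of Theorems 1 and 2

**The dual curve.** Let $(C,F)\in\mathcal J^0$. The complex $\Phi F$ computes $H^*(C,F\otimes P)$ for $P\in\hat A$. It is represented by a map $V_0\to V_1$ of vector bundles of equal rank. The determinant of this map cuts out the intersection $\hat C$ of $\hat A$ with a translate of the theta divisor of $C$. Thus $\hat C$ is the zero divisor of (4).

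The singular locus of the theta divisor has codimension at least three in $\operatorname{Jac}C$ [ACGH, Ch. VI]. By Kleiman's transversality theorem, a general translate of the surface $\hat A$ misses this locus and meets the smooth locus transversally. So $\hat C$ is smooth for general $F$.

For such $F$ we have $\Phi F=G[-1]$, where $G=\operatorname{coker}(V_0\to V_1)$ is a line bundle on $\hat C$. By (c), $\hat C$ has class $\hat\ell$ and $\chi(G)=0$. We obtain a rational map
$$\mathfrak D:\mathcal J^0(A)\dashrightarrow\mathcal J^0(\hat A),\qquad (C,F)\mapsto(\hat C,G).$$

This map is injective on the open set just described, because $\Phi$ is an equivalence. Both spaces are irreducible of dimension $2g$, so $\mathfrak D$ is birational. By (3), it is symplectic once the two-form on $\hat A$ is rescaled. By (b) applied to $\hat A$, the fibres of $(C,F)\mapsto\hat C$ are therefore Lagrangian.

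**Commutativity.** Take two nearby points on one of these fibres. The two functions (4) have the same divisor and have growth of order at most two. Their quotient is therefore the exponential of a polynomial of degree at most two in $\xi$. The quotient is $\mathbb Z^2$-periodic, so it equals $\text{const}\cdot e(m\cdot\xi)$ with $m\in\mathbb Z^2$. By continuity along the fibre, $m=0$.

Hence the functions $\Theta_m/\Theta_0$ are locally constant on the leaves of a Lagrangian foliation, so they Poisson commute on $\mathcal J^0$. They depend on $a$ only through $T$, so Lemma 6(3) applies. They therefore commute on $\mathcal X(A)$.

**Duality and independence.** The set of $F$ for which $\hat C$ is smooth is invariant under twisting by $\hat A$. Since $\hat A+P_C=\operatorname{Jac}C$, this set meets every $P_C$-torsor in a dense open subset.

By (c), $\mathfrak D$ interchanges the two determinant conditions of §2.3, up to inversion and $(-1)^*$. It therefore maps $\mathcal X(A)$ birationally and symplectically onto a fibre $\mathcal X^0(\hat A)$. All such fibres are isomorphic through translations and twists, and we take this one as $\mathcal X(\hat A)$.

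In particular, $\hat C$ ranges over a dense open subset of a linear system of dimension $d-1$. By (4), the theta ratios determine $\hat C$. Hence $d-1$ of them are independent. This proves Theorem 1 and the first exchange in Theorem 2. The second exchange, and the statement about applying the map twice, follow from $\hat\Phi\Phi=(-1)^*[-2]$.

**Type $(1,N)$.** The lattice of $\hat A$ is spanned by $\sum_{i\le N}\alpha_i$, $\alpha_{N+1}$, $\sum_{i\le N}\beta_i$ and $\beta_{N+1}$. By (1), in the coordinate $\xi$ these vectors are
$$(1,0),\quad(0,1),\quad(\tau,N\eta),\quad(\eta,\sigma).$$
Interchanging the two coordinates gives $A(\sigma,\tau,\eta)$. This completes the proof of Theorem 2. ∎

In this case the dual curve is explicit. By (1), $\Theta_{j+N}=e(j\tau+N\tau/2)\Theta_j$ on $\mathcal X(A)$. So (4) shows that $\hat C$ has the equation
$$\sum_{j=0}^{N-1}H_j\sum_{\substack{k\equiv j\ (N)\\ l\in\mathbb Z}}e\Big(\frac{\tau(k^2-j^2)}{2N}+\eta kl+\frac{\sigma l^2}2+k\xi_1+l\xi_2\Big)=0. \tag{5}$$
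The Hamiltonians $H_j$ are thus the coefficients of the dual Seiberg–Witten curve.

## 4. Particles: proof of Theorem 3

Let $D=\operatorname{diag}(N,M)$, and let $\Pi$ lie in the Siegel upper half-space of degree two. Put
$$p=e(N\Pi_{11}),\quad t=e(\Pi_{12}),\quad w=e(M\Pi_{22}),\qquad A=\mathbb C^2/(\mathbb Z^2+\Pi D\mathbb Z^2).$$
The $d$ functions
$$f_\rho(v)=\sum_{m\in\rho+D\mathbb Z^2}e(\tfrac12m\cdot\Pi m+m\cdot v),\qquad\rho\in\mathbb Z^2/D\mathbb Z^2,$$
form a basis of sections of an ample line bundle $L$. As always, we assume that $|L|$ contains a smooth curve. For $M=1$ and $(p,w,t)=(e(\sigma),e(\tau),e(\eta))$, the surface is $A(\tau,\sigma,\eta)$ with its coordinates interchanged.

Let $\Sigma=\{(v_1,\dots,v_d)\in(\mathbb C^2)^d:\sum v_j=0\}$, and put $(x_j,y_j)=e(v_j)$ componentwise. Let $\operatorname{Kum}$ be the generalized Kummer variety, which parametrizes length-$d$ subschemes of $A$ with sum zero. It is smooth, projective and symplectic. Its only holomorphic two-form, up to scale, is the one induced by $\sum_j\omega(v_j)$ [Be].

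### The determinant

Expand $\Delta(v)=\det f_\rho(v_j)$ as a sum over admissible tuples $m_j=(k_j,n_j)$. Let $\Delta_m$ be the part with $\sum m_j=m$. Adding the same $l\in\mathbb Z^2$ to all $m_j$ shows that, on $\Sigma$,
$$\Delta_{m+dl}=\pm\, e\big(m\cdot\Pi l+\tfrac d2\,l\cdot\Pi l\big)\,\Delta_m .$$
So each $\Delta_m|_\Sigma$ is a nonzero constant times one of the series (2), and those series converge. For $v\in\Sigma$ and $u\in\mathbb C^2$ we obtain
$$\Delta(v_1+u,\dots,v_d+u)=\sum_cS_c(v)\,\varphi_c(u). \tag{6}$$
The $\varphi_c$ are fixed nonzero functions with disjoint Fourier supports.

The map in the next lemma is the one studied in [G, Y]. We include a proof of the form we need.

**Lemma 7.** There is a birational map $\psi:\mathcal X^{-1}(\hat A)\dashrightarrow\operatorname{Kum}$ that is symplectic up to a nonzero constant. Under it, $[S_c]$ are homogeneous linear coordinates on the base linear system $|\hat L|$. In particular, the $h_c$ Poisson commute.

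*Proof.* By §3, the class $\hat\ell$ contains smooth curves. Let $G$ be a line bundle with $\chi(G)=-1$ on such a curve $\hat C$. Its transform is represented by a map $V_0\to V_1$ of bundles on $A$, with $\operatorname{rk}V_1=\operatorname{rk}V_0+1$.

Effective classes have codimension two in $\operatorname{Pic}^{g-2}\hat C$. So for general $G$ this map is fibrewise injective outside a finite set. Its cokernel has projective dimension at most one and is a line bundle outside that set. The cokernel is therefore torsion-free of rank one.

By (c), $\Phi^{-1}(G[-1])=I_Z\otimes L'$, where $c_1(L')=\ell$ and $Z$ has length $d$. The two determinant conditions fix $L'$ and the sum of $Z$. Choose them so that $L'=L$ and $Z\in\operatorname{Kum}$. As in §3, twisting invariance, injectivity and a dimension count give a birational map $\psi$. It is symplectic up to a constant, by (3) and the uniqueness of the two-form on $\operatorname{Kum}$.

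There is an exact sequence
$$0\to\Phi(L)\to\Phi(L|_Z)\to G\to0 .$$
It shows that $\hat C$ is the divisor on which the evaluation map $H^0(L\otimes P)\to H^0(L\otimes P|_Z)$ degenerates. The pullback of this divisor under the isogeny $u\mapsto t_u^*L\otimes L^{-1}$ is the divisor of (6).

For $v\in\Sigma$, the functions (6) are sections of the same line bundle $L^d$. Their divisors fill a dense subset of the linearly embedded space $|\hat L|\cong\mathbb P^{d-1}$. So they span a space of dimension $d$, which must be the span of the $\varphi_c$. This proves the claim about coordinates. Commutativity follows from Lemma 6(1). ∎

*Proof of Theorem 3.* Over a small ball of smooth curves in $|\hat L|$, both $\mathcal X^{-1}(\hat A)$ and $\mathcal X^0(\hat A)$ are torsors under the family $P_{\hat C}$. Shrink the ball and identify the two torsors by choosing a Lagrangian section of each.

By (b), the difference of their symplectic forms is pulled back from the base. It vanishes on the section, so it is zero. Composing this identification with $\psi^{-1}$ and $\mathfrak D^{-1}$ gives the required map.

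For $M=1$, equation (5) and Lemma 7 show that $[\Theta_j]$ and $[S_c]$ are two systems of linear coordinates on the same projective space. ∎

## 5. Proof of Theorem 4

There is nothing to prove for $d=2$, so assume $d\ge3$. We study the first nonzero term of the commutators in powers of $\hbar=\log q$, in the spirit of [GvS]. Compactness will show that this term is a classical integral of motion. A normal form argument will then show that it is zero.

### 5.1 The ring and the leading monomials

Give the variables rationally independent real weights $\nu$, with
$$0<\nu(y_j)\ll\nu(x_i)-\nu(x_{i+1})\ll\nu(p),\ \nu(w).$$
We use series that have only finitely many monomials below each weight. The *leading* monomial is the one of least weight.

The exponents $\epsilon_N,\epsilon_M$ grow quadratically. So each $S_c$ is such a series, and its leading monomial occurs at $p=w=0$. Its leading coefficient is $\pm$ a power of $t$. Hence $S_0$ is invertible, and the coefficients of $\mathsf H_c$ are Laurent polynomials in $t$ and $q^{1/d}$. It therefore suffices to treat $t$ as an indeterminate and $q=e^\hbar$ as a formal series.

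In normal ordering, the operator product is
$$f\star f'=\sum_\alpha\frac{\hbar^{|\alpha|}}{\alpha!}\,(y\partial_y)^\alpha f\;(x\partial_x)^\alpha f' .$$
Here functions on $\Sigma$ are extended so as to be invariant under common translations.

Let $\mu_c$ be the leading monomial of $h_c$. Centred exponents $(\bar k,\bar n)$ form a symplectic vector space of dimension $2d-2$.

**Lemma 8.** The exponents of the $\mu_c$ span a Lagrangian subspace $\Lambda$.

*Proof.* The $h_c$ Poisson commute, so their leading monomials do too. It remains to show that the span has dimension $d-1$.

At $p=w=0$ we have $0\le k_j\le N$, and exactly $c_1$ of the $k_j$ equal $N$. In the leading monomial the $k_j$ are nondecreasing, so $k_j=\lfloor(j-1+c_1)/M\rfloor$.

The residues of the $k_j$ modulo $N$ divide the index set $\mathbb Z/d$ into $N$ cyclic intervals of length $M$. On each interval, the $n_j$ are a permutation of either $0,\dots,M-1$ or $1,\dots,M$. The second alternative occurs on exactly $c_2$ intervals. So increasing $c_2$ by one multiplies the leading monomial by $\prod_{j\in I}y_j$ for one further interval $I$, up to centring.

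Modulo $(1,\dots,1)$, these increments span the same space as the indicator vectors of all cyclic intervals of length $M$. Those vectors form a circulant matrix. Its rank is $d-M+1$, because $1+\zeta+\dots+\zeta^{M-1}$ vanishes at exactly $M-1$ of the $d$-th roots of unity. This gives $d-M$ independent centred exponents with zero $x$-part.

Increasing $c_1$ by one changes $k$ by the indicator vector of a residue class modulo $M$. These $M-1$ vectors are independent modulo $(1,\dots,1)$. The total is $d-1$. ∎

Suppose that Theorem 4 fails. Let $r$ be the smallest power of $\hbar$ occurring in any commutator, and write
$$[\mathsf H_c,\mathsf H_{c'}]_\star=\hbar^r\gamma_{cc'}+O(\hbar^{r+1}).$$
Each coefficient of the commutator is a differential polynomial in the functions (2), divided by a power of $S_0$. An identity between such expressions holds formally if and only if it holds analytically for generic $\Pi$. In §§5.2–5.3 we fix a generic $\Pi$ and write $\gamma=\gamma_{cc'}$.

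### 5.2 The obstruction on the Kummer variety

The $S_c$ are antisymmetric in the particles and invariant under integer shifts of the $v_j$ that preserve $\Sigma$.

Consider a shift $v_j\mapsto v_j+\Pi Dl_j$ with $l_j\in\mathbb Z^2$ and $\sum l_j=0$. Reindexing the sums shows that all $S_c$ are multiplied by the same factor $\text{const}\cdot x^ky^n$. Since $x^ky^nS_c=x^k\star S_c\star y^n$, the shift replaces $\mathsf H_c$ by $y^{-n}\star\mathsf H_c\star y^n$. Conjugation does not change the first nonzero $\hbar$-coefficient.

Hence $\gamma$ is periodic and symmetric, and it defines a meromorphic function on $\operatorname{Kum}$. Its poles lie on $\{S_0=0\}$ and possibly on the divisor $\mathcal E$ of nonreduced subschemes. The divisor $\mathcal E$ is irreducible for $d\ge3$ [Be].

The next lemma is an elementary local form of the quantization of the Hilbert scheme; compare [KR].

**Lemma 9.** The function $\gamma$ has no pole along $\mathcal E$.

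*Proof.* Near a general point of the diagonal $v_1=v_2$, use the conjugate coordinates $X=\log(x_1/x_2)$ and $Y=\frac12\log(y_1/y_2)$. Let $\zeta$ denote the remaining linear Darboux coordinates, which are symmetric in particles 1 and 2, centred at the point. Every $S_c$ is odd in $(X,Y)$.

We have $\partial_XS_0\ne0$ at this point. Since $\Pi$ is generic, it suffices to check this at $p=w=0$. There $S_0$ is a monomial times $\det(x_j^ky_j^n)$, with $0\le k<N$ and $0\le n<M$. Evaluation and $x$-differentiation at one point are independent functionals on these monomials, because $N\ge2$. Evaluations at $d-2$ further general points complete them to a basis.

Put $s=Y/X$. Then $(X^2,s,\zeta)$ are local coordinates on $\operatorname{Kum}$ at a point of $\mathcal E$. Inside $\mathbb C((X))[[s,\zeta,\hbar]]$, let $\mathcal W$ be the set of sums
$$\sum_{l,m\ge0}\hbar^l\,b_{lm}(X^2,\zeta)\star s^{\star m},$$
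where the $b_{lm}$ are formal power series. These sums converge in the filtration by total degree in $(s,\hbar)$, and $\star$ respects this filtration.

We have $[s,b]_\star=\hbar X^{-1}\partial_Xb$, and $X^{-1}\partial_X$ preserves power series in $X^2$. So $\mathcal W$ is a complete subalgebra. The lowest $\hbar$-coefficient of any nonzero element of $\mathcal W$ lies in $\mathbb C[[X^2,s,\zeta]]$.

Next, $Y=X\star s$ and $Y\star X=X^2\star s+\hbar$. By induction, $Y^m\in\mathcal W$ for even $m$, and $Y^m\in X\star\mathcal W$ for odd $m$. Thus every power series that is odd in $(X,Y)$ lies in $X\star\mathcal W$.

Write $S_c=X\star F_c$ with $F_c\in\mathcal W$. Since $\partial_XS_0\neq0$, the element $F_0$ has a nonzero constant term and is invertible in $\mathcal W$. The common factor $X$ cancels:
$$\mathsf H_c=F_0^{-1}\star F_c\in\mathcal W.$$
So the commutators lie in $\mathcal W$, and the meromorphic function $\gamma$ expands as a power series in $(X^2,s,\zeta)$. It is regular at a point of the irreducible divisor $\mathcal E$, so it has no pole along $\mathcal E$. ∎

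### 5.3 The obstruction is an integral of motion

**Lemma 10.** The $S_c$ have no common zero divisor on $\Sigma$.

*Proof.* Suppose they have one. By (6), $\Delta$ then vanishes on an irreducible divisor in $A^d$ that is invariant under common translations. This divisor dominates $A^{d-1}$ under a projection forgetting one point, say the last. Over a general $(v_1,\dots,v_{d-1})$ it contains a curve $\Gamma$.

For general $u$, the points $v_1+u,\dots,v_{d-1}+u$ lie on a unique member of $|L|$. That member is smooth and irreducible. It contains $\Gamma+u$, so it equals $\Gamma+u$. But $L$ is ample, so $\Gamma+u\in|L|$ for only finitely many $u\in A$. This is a contradiction. ∎

**Lemma 11.** $\{\gamma,h_c\}=0$ for every $c$.

*Proof.* By Lemmas 9 and 10, the map $[S_c]$ is defined at a general point of each polar divisor of $\gamma$. Its value there lies in the hyperplane $S_0=0$ of $|\hat L|$.

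Let $\mathcal Y\subset\mathcal X^{-1}(\hat A)$ be the part lying over the complement of this hyperplane. Since $\operatorname{Kum}$ is projective, $\psi$ is defined on $\mathcal Y$ outside codimension two. Wherever it is defined it is a local isomorphism, because it pulls back one symplectic form to a nonzero multiple of another.

A polar divisor of $\gamma\circ\psi$ in $\mathcal Y$ would therefore dominate a polar divisor of $\gamma$. It would then lie over the removed hyperplane, which is impossible. So $\gamma\circ\psi$ is holomorphic on $\mathcal Y$.

The fibres of $\mathcal Y$ are compact and connected, so $\gamma\circ\psi$ is constant on them. They are also Lagrangian, and the lemma follows. ∎

### 5.4 The obstruction vanishes

We return to formal series. Call a monomial *resonant* if its exponent lies in $\Lambda$. Resonant monomials $\star$-commute with each other. By Lemma 8, a monomial that Poisson commutes with every $\mu_c$ is resonant.

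Let $\mathcal M$ be the monoid generated by the ratios of the monomials of each $S_c$ to its leading monomial. Its elements other than $1$ have positive weight, and only finitely many lie below any bound. Each $\mathsf H_c$ is $\mu_c$ times a series over $\mathcal M$.

The functions $\tilde\gamma_{cc'}=\gamma_{cc'}/(h_ch_{c'})$ are also series over $\mathcal M$. Let $\mu_*$ be the monomial of least weight occurring in any of them. Fix an index $b$ such that $\mu_*$ occurs in some $\tilde\gamma_{cb}$. Taking leading terms in Lemma 11 shows that $\mu_*$ is resonant.

Choose positive integers $n_c$, and put $\mu=\prod\mu_c^{n_c}$, so that:

1. $\mu_*$ occurs in $\sum_cn_c\tilde\gamma_{cb}$;
2. $\mu$ commutes with no nonresonant $m\in\mathcal M$ of weight at most $\nu(\mu_*)$.

These conditions exclude only finitely many proper linear subspaces of vectors $(n_c)$, so such a choice exists.

Let $\mathsf K$ be the $\star$-product of the $\mathsf H_c^{n_c}$ in any order. Then
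$$[\mathsf K,\mathsf H_b]_\star=\hbar^r\,h_b\prod_ch_c^{n_c}\sum_cn_c\tilde\gamma_{cb}+O(\hbar^{r+1}). \tag{7}$$
The $\hbar^r$-coefficient has leading monomial $\mu\mu_b\mu_*$, which is resonant.

Now list the finitely many nonresonant $m\in\mathcal M$ with $\nu(m)\le\nu(\mu_*)$ in order of increasing weight. By condition 2, $\hbar^{-1}[m,\mu]_\star$ is $\mu m$ times a unit of $\mathbb C[[\hbar]]$. So, for a suitable $\lambda\in\mathbb C(t)[[\hbar]]$, the automorphism $\exp(\lambda\hbar^{-1}\operatorname{ad}m)$ removes the term $\mu m$ from $\mathsf K$. It does not change any term of smaller weight.

Apply these automorphisms in turn, and let $\mathsf K'$ and $\mathsf H_b'$ be the images of $\mathsf K$ and $\mathsf H_b$. Every term of $\mathsf K'$ of weight at most $\nu(\mu\mu_*)$ is resonant.

Only these terms can contribute to the coefficient of $\mu\mu_b\mu_*$ in $[\mathsf K',\mathsf H'_b]_\star$. To produce a resonant monomial, they must be multiplied by resonant terms of $\mathsf H_b'$, and with those they commute. So this coefficient is zero.

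On the other hand, each automorphism is $\mathbb C(t)[[\hbar]]$-linear and differs from the identity by a weight-raising map. It therefore preserves the leading term of the $\hbar^r$-coefficient in (7). So the coefficient of $\mu\mu_b\mu_*$ is nonzero. This contradiction proves Theorem 4. ∎
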